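# Computing the Chromatic Number in Time $2^{\,n-n^{3/7-o(1)}}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 2006, the best known bound for computing the chromatic number of an arbitrary $n$-vertex graph has been $2^n n^{O(1)}$. We give a deterministic algorithm with running time $O(2^{\,n-n^{3/7}/\log^6 n})$. The main step is structural. Outside two cases that are treated directly, every optimal coloring has a union of color classes that covers about half the graph and fails a simple statistical test of randomness. The test is linear or quadratic, has a short description, and tolerates small perturbations. This lets an output-sensitive convolution cross the middle of the subset lattice without visiting most of it.

## 1. Introduction

Jansen and Nederlof [1] showed that the chromatic number $\chi(G)$ can be computed in randomized time $O^*(2^{\mathrm{ctw}})$, given a layout of cutwidth $\mathrm{ctw}$. They obtained a bound independent of the number of colors by compressing the partial solutions that cross a bottleneck. We consider the basic question behind this line of work: with no restriction on the graph or on the number of colors, can one beat $2^n$?

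### Previous results

Björklund, Husfeldt and Koivisto [2] compute $\chi(G)$ in time $O^*(2^n)$, where $O^*$ hides factors polynomial in $n$. Faster algorithms are known for restricted inputs or under a conjecture.

- **Bounded degree.** Time $O((2-\varepsilon)^n)$ suffices, with $\varepsilon$ depending on the degree [3].
- **Few colors.** For every fixed $k$, $k$-colorability can be decided in time $O((2-\varepsilon_k)^n)$, by Zamir [5, 6] and Pratt [7]. The recent refutations of the Exponential Time Hypothesis [9, 10] improve this to $2^{o(n)}$.
- **Many colors, or tiny classes.** There is an exponential saving when $\chi(G)=\Omega(n)$ [4]. The set cover algorithm of Koana, Kumabe and Nederlof [12] (see also [13]) gives time $2^{o(n)}$ when all independent sets have size $o(\sqrt{\log n})$.
- **Conditionally.** The asymptotic rank conjecture implies time $O((2-\varepsilon)^n)$ for all graphs [8].

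None of the unconditional results covers, for example, dense graphs with $\sqrt n$ color classes of size $\sqrt n$. A bound of $2^{n-\Omega(\sqrt n)}$ is known for counting Hamiltonian cycles [15]. To our knowledge, no superpolynomial saving over $2^n$ was known for the chromatic number.

### Our result

Logarithms are to base two. Put
$$\gamma(n,k)=\max\left\{\frac{n^{3/7}}{\log^6 n},\ \frac{n}{k^{4/3}\log^{13}n}\right\}.$$

**Theorem 1.** There is a deterministic algorithm that, given an $n$-vertex graph $G$ and an integer $1\le k\le n$, runs in time $O(2^{n-\gamma(n,k)})$ and either computes $\chi(G)$ or correctly reports that $\chi(G)>k$. In particular, the chromatic number of every graph can be computed in time
$$O\big(2^{\,n-n^{3/7}/\log^6 n}\big).$$

We do not reach $O((2-\varepsilon)^n)$, which remains open. The result is asymptotic, and its hidden constants are very large.

Besides classical tools, we use one recent result. We state it in the form given in [11].

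**Theorem A** ([9, Theorem 1.1]; see also [10]). For every fixed clause width, the satisfying assignments of a CNF formula with $N\ge20$ variables and $M$ clauses can be counted deterministically in time $(N+M)^{O(1)}2^{O(N\log\log N/\sqrt{\log N})}$.

Theorem A is used only in Lemma 5, where polylogarithmically many classes cover most of the graph. It is not needed for graphs having an optimal coloring in which at least half the vertices lie in classes of size below $n/\lceil\log n\rceil^{30}$.

### Overview

The chromatic numbers of all vertex sets of size at most $(\frac12-w)n$ can be tabulated in time $O^*(2^{n-\Omega(w^2n)})$. We therefore look for a partition $V=A\cup B\cup C$ into unions of optimal color classes, with $A$ and $C$ slightly below half and $B$ small. If we can confine $A$ and $B$ to families whose sumset over $\mathbb F_2$ is small, the three parts can be combined quickly.

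Suppose the classes have about $sn$ vertices each. If $s$ is small, there are many ways to choose $A$. We can make it biased on a fixed set of about $1/s$ vertices, which saves about $1/s$ in the exponent.

If $s$ is larger, we use the edges. No edge lies inside a class, so a random union of classes spans slightly fewer edges than a random set of the same volume. On a suitable subgraph, this deficit survives the perturbation by $B$ and saves about $ns^{4/3}$. Every obstruction to finding such a subgraph yields either a linear test or a direct algorithm. The two savings balance at $s=n^{-3/7}$.

Several ingredients are known. Three-way partitions are used for coloring in [8], and the freedom in choosing half of a solution is used in [4]. Guessing a few colors to shorten lists appears in [5]. Lemma 3 adapts standard sparse convolution ideas, as in [16]. The new contribution is the structural analysis in Sections 4–6.

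## 2. Algorithmic tools

Let $G=(V,E)$ and $L=\lceil\log n\rceil$. We assume that $n$ exceeds a sufficiently large absolute constant. All implicit constants are absolute.

We write $\chi(X)=\chi(G[X])$ and $\mu(X)=|X|/n$, and call $\mu(X)$ the *mass* of $X$. For $y\in\mathbb R^V$ we write $y(X)=\sum_{v\in X}y_v$. Sets are identified with their indicator vectors, and $\oplus$ is symmetric difference.

We use Hoeffding's inequality in the following form. A sum of independent variables with ranges of lengths $c_i$ exceeds its mean by at least $u$ with probability at most $\exp(-2u^2/\sum c_i^2)$.

### Advice

We describe a single procedure that receives $G$ and an advice string. The advice names one of the cases below and supplies the data for that case. **For every advice string, every number printed by the procedure is at least $\chi(G)$.**

We say that $G$ *admits saving $g$* if, for some advice string of length $\ell$, the procedure prints $\chi(G)$ within $2^{n-g-\ell}$ steps. We will prove:

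> **(★)** Every sufficiently large graph admits saving $2\gamma(n,\chi(G))$.

This implies Theorem 1. Put $g=\lfloor2\gamma(n,k)\rfloor$. For each $\ell\le n-g$, run every advice string of length $\ell$ for $2^{n-g-\ell}$ steps. The total time is $O^*(2^{n-g})=O(2^{n-\gamma(n,k)})$. If $\chi(G)\le k$, the least printed number is $\chi(G)$, because $\gamma$ is nonincreasing in $k$. Otherwise no number at most $k$ is printed.

Polynomial factors and $O(L)$ bits of advice reduce a saving by $O(L)$, which will always be negligible. All numerical parameters below are algebraic numbers of bounded degree with $O(L)$-bit descriptions. They can therefore be supplied as advice and compared in polynomial time.

### Tables and sumsets

**Lemma 2** (trimmed Möbius inversion [3]). For $0<w<\frac12$, the values $\chi(X)$ for all $X$ with $\mu(X)\le\frac12-w$ can be computed in time $O^*(2^ne^{-2w^2n})$.

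*Proof.* By Hoeffding's inequality there are at most $2^ne^{-2w^2n}$ such sets. The number $a(X)$ of independent subsets of $X$ satisfies $a(X)=a(X\setminus\{v\})+a(X\setminus N[v])$ for $v\in X$. The set $X$ is $k$-colorable exactly when
$$\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}a(Y)^k>0.$$
Compute these sums one coordinate at a time. Each entry depends only on entries indexed by its subsets, so the computation stays inside the stated family. ∎

**Lemma 3.** Given nonempty sets $\mathcal A,\mathcal B\subseteq\mathbb F_2^n$, the sumset $\mathcal A\oplus\mathcal B$ can be listed deterministically in time $O^*(|\mathcal A\oplus\mathcal B|)$.

*Proof.* Let $\mathcal A_i,\mathcal B_i$ be the projections to the first $i$ coordinates, and let $\Sigma_i=\mathcal A_i\oplus\mathcal B_i$. All these sets have size at most $|\Sigma_n|$. We compute $\Sigma_i$ from its superset $W=\Sigma_{i-1}\times\{0,1\}$.

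Let $U\subseteq W$ be the set of undecided candidates, and choose $\ell$ with $2|W|\le2^\ell<4|W|$. We construct a linear map $h:\mathbb F_2^i\to\mathbb F_2^\ell$ row by row. Call $(u,u')\in U\times W$ a *collision* if $u\ne u'$ and all rows chosen so far agree on $u$ and $u'$.

A random new row halves the number of collisions in expectation, and we find a row at least this good by conditional expectations. Once some entries of the row are fixed, the fate of a pair is determined if it agrees on all remaining coordinates. Any other pair survives with probability $\frac12$. The required counts are obtained by sorting, in time $O^*(|W|)$.

After $\ell$ rows there are at most $|U|/2$ collisions, so at least half of the elements $u\in U$ collide with no other element of $W$. Such a $u$ lies in $\Sigma_i$ exactly when $h(u)\in h(\mathcal A_i)\oplus h(\mathcal B_i)$. The Walsh–Hadamard transform computes this last set in time $O^*(2^\ell)$. After $O(n)$ rounds, every candidate is decided. ∎

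### Filters

For the rest of the paper, fix an optimal coloring $I_1,\dots,I_q$, so $q=\chi(G)$. A *union* means a union of some of these classes.

A *filter* is a triple $(\mathcal A,\mathcal B,w)$, where $\mathcal A,\mathcal B\subseteq2^V$ have polynomial-time membership tests. It *succeeds* if $V$ can be partitioned into unions $A,B,C$, each of mass at most $\frac12-w$, with $A\in\mathcal A$ and $B\in\mathcal B$.

**Lemma 4.** Given a filter, in time $O^*(2^ne^{-2w^2n}+|\mathcal A\oplus\mathcal B|)$ one can print a list of upper bounds on $\chi(G)$ that contains $\chi(G)$ if the filter succeeds.

*Proof.* Compute the table of Lemma 2. For all $a,a',k,k'\le n$, extract from the table the families
$$\{X\in\mathcal A:|X|=a,\ \chi(X)=k\},\qquad\{X\in\mathcal B:|X|=a',\ \chi(X)=k'\},$$
and list their sumset using Lemma 3.

A member $Z$ of the sumset with $|Z|=a+a'$ is a disjoint union of one set from each family. For each such $Z$ whose complement is in the table, print $k+k'+\chi(V\setminus Z)$. This is an upper bound on $\chi(G)$. For the partition witnessing success, it equals $q$. ∎

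## 3. The sizes of the color classes

Put $\mu_i=\mu(I_i)$ and order the classes so that $\mu_1\ge\dots\ge\mu_q$. Fix the constants
$$\eta=10^{-4},\qquad\kappa=\eta/20,\qquad K=40/\kappa.$$
Let $i_0$ be the least index with $\mu_1+\dots+\mu_{i_0}\ge\frac12+\eta$, and put
$$s=\mu_{i_0}.$$
Call $I_i$ *big* if $i<i_0$, and *small* otherwise. Every small class has mass at most $s$. The small classes have total mass $\varphi>\frac12-\eta$, so
$$s\ge0.49/q.\tag{1}$$

**Lemma 5.** If $s\ge L^{-30}$, then $G$ admits saving $\Omega(n)$.

*Proof.* Here $i_0\le L^{30}$. For every $X$ of mass at most $\frac12-\eta$, test whether $G-X$ is $i_0$-colorable, and if so print $i_0+\chi(X)$. The choice $X=I_{i_0+1}\cup\dots\cup I_q$ prints $q$. By Lemma 2, it suffices to perform each test in time $2^{o(n)}$.

We use a digit encoding, as in [14]. Write each color with 120 digits in base $\lceil L^{1/4}\rceil$. Represent a digit $x$ by the Boolean variables $[x\ge1],[x\ge2],\dots$, made consistent by 2-clauses. The statement that a vertex has a given code is then a conjunction of at most 240 literals. Clauses of width at most 480 forbid unused codes and monochromatic edges. There are $O(nL^{1/4})$ variables, so Theorem A gives time $2^{O(n\log L/L^{1/4})}=2^{o(n)}$. ∎

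**Lemma 6.** If $s<L^{-30}$ and $\mu_1+\mu_2>\frac12-22\eta$, then $G$ admits saving $\Omega(n)$.

*Proof.* Extend $I_1$ to a maximal independent set $J_1$. Extend $I_2\setminus J_1$ to a maximal independent set $J_2$ of $G-J_1$. Then $\mu(J_1)>0.24$, and $X=V\setminus(J_1\cup J_2)$ has mass at most $\frac12+22\eta$.

Big classes contribute mass at most $23\eta$ to $X$. Remove from $X$ its intersections with small classes, one at a time, until its mass is at most $\frac12-\eta$. The removed set $B$ has mass at most $24\eta$, and
$$q=2+\chi(B)+\chi(X\setminus B).$$

An $N$-vertex graph has at most $3^{N/3}$ maximal independent sets, and they can be listed with polynomial delay [17]. Hence there are at most $3^{1.76n/3}<2^{0.93n}$ choices for $(J_1,J_2)$, and at most $2^{0.03n}$ for $B$. Try all of them, using Lemma 2 with $w=\eta$. Print $2+\chi(B)+\chi(X\setminus B)$ whenever both sets are in the table. ∎

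From now on we assume
$$s<L^{-30},\qquad\mu_1+\mu_2\le\tfrac12-22\eta.\tag{2}$$

Call a union $A$ a *$w$-half* if $\frac12-3w\le\mu(A)\le\frac12-w$ and the small classes outside $A$ have total mass at least $\kappa$. An *arc* is an oriented edge of $G$. For a set $F$ of arcs, $F[X]$ is the number of its arcs with both ends in $X$.

**Lemma 7.** Let $2s\le w\le\kappa/200$ and let $A$ be a $w$-half. Let $\omega\in\mathbb R_{\ge0}^V$, and let $F$ be a set of arcs. Then $V\setminus A$ can be partitioned into unions $B,C$, each of mass at most $\frac12-w$, with
$$\omega(B)\le Kw\,\omega(V),\qquad F[B]\le K^2w^2|F|.$$

*Proof.* Put each small class outside $A$ into $B$ independently with probability $\pi=8w/\kappa\le1/25$.

We have $\mathbb E\mu(B)\ge8w$ and $\operatorname{Var}\mu(B)\le s\,\mathbb E\mu(B)$. By Chebyshev's inequality, $\Pr[\mu(B)<4w]\le s/(2w)\le\frac14$.

The ends of an arc lie in different classes, so $\mathbb EF[B]\le\pi^2|F|$. By Markov's inequality, each of the events
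$$\mu(B)>5\pi,\qquad\omega(B)>5\pi\,\omega(V),\qquad F[B]>5\pi^2|F|$$
has probability at most $\frac15$.

Some outcome avoids all four events. It has $\mu(B)\le\frac15$, and the remaining set $C$ has mass at most $\frac12+3w-4w$. The other two bounds follow from $5\pi=Kw$. ∎

## 4. Linear filters

For $y\in\mathbb R^V$, define $\delta(y)\in\mathbb R^q$ by
$$\delta_i(y)=y(I_i)-\mu_i\,y(V).$$
This vector measures how unevenly $y$ is distributed over the color classes. The next proposition turns any known, sufficiently uneven vector into a saving.

**Proposition 8.** Let $y\ne0$ be an integer vector with polynomially bounded entries, computable in polynomial time from $G$ and $\ell$ bits of advice. Put $\Delta=\|\delta(y)\|_1$. If $\Delta\ge sL\|y\|_1$, then $G$ admits saving
$$\Omega\big(\Delta^2/\|y\|_2^2\big)-\ell-O(L).$$

*Proof.* Put $\bar y_v=y_v-y(V)/n$ and $\delta=\delta(y)$. Then $\delta_i=\bar y(I_i)$ and $\sum_i\delta_i=0$. Also $\Delta\le\|\bar y\|_1\le2\|y\|_1$ and $\|\bar y\|_2\le\|y\|_2$. Set
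$$w=\frac{\eta\Delta}{128K\|y\|_1}.$$
Then $2s\le w\le\kappa/200$. We first construct a $w$-half $A$ with $\bar y(A)\ge\eta\Delta/32$.

Let $r=\varphi^{-1}\sum_{i\text{ small}}\delta_i$ and $\hat\delta_i=\delta_i-r\mu_i$. The entries of $\hat\delta$ sum to zero over the small classes, and to $-r$ over all classes. Consequently
$$|r|\le3\Delta,\qquad\Delta\le\|\hat\delta\|_1+|r|\le2\|\hat\delta\|_1.$$

*Step 1: the big classes.* We choose signs $\xi_i\in\{\pm1\}$ for the big classes such that
$$\Big|\sum_{i\text{ big}}\mu_i\xi_i\Big|\le\tfrac12-2\eta,\qquad\sum_{i\text{ big}}\xi_i\hat\delta_i\ge\tfrac13\sum_{i\text{ big}}|\hat\delta_i|.\tag{3}$$
Start with $\xi_i=\operatorname{sign}\hat\delta_i$, where $\operatorname{sign}0=1$. If the first inequality holds, we are done.

Otherwise the big classes have total mass between $\frac12-2\eta$ and $\frac12+\eta$, and one of the two signs has mass below $1.5\eta$. By (2), the big classes other than $I_1,I_2$ have mass above $20\eta$.

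We can therefore divide the big classes into three groups, each of mass at least $4\eta$. If $\mu_3\ge4\eta$, take $\{I_1\}$, $\{I_2\}$ and the rest. Otherwise, greedily form two groups with mass in $[4\eta,8\eta)$ from $I_3,I_4,\dots$, and take the rest as the third group.

Flip all signs in the group with the least $\sum|\hat\delta_i|$. The second inequality of (3) holds. Each sign now has mass at least $2.5\eta$, so the first holds as well.

*Step 2: a fractional solution.* For each small class put $\xi_i=\frac\eta4\operatorname{sign}\hat\delta_i+\rho$, where $\rho$ is chosen so that $\sum_{i=1}^q\mu_i\xi_i=-4w$. By (3),
$$|\rho|\le\frac{\frac12-2\eta+4w}{\varphi}+\frac\eta4\le1-\frac\eta2.$$
Thus $|\xi_i|\le1-\eta/4$ for all small classes.

Put $a_i=(1+\xi_i)/2\in[0,1]$. Then
$$\sum_i\mu_ia_i=\tfrac12-2w,\qquad\sum_{i\text{ small}}\mu_i(1-a_i)\ge\frac{\varphi\eta}8>\frac\eta{17},$$
and
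$$2\langle\delta,a\rangle=\langle\delta,\xi\rangle=\langle\hat\delta,\xi\rangle-4wr\ge\frac\eta4\|\hat\delta\|_1-12w\Delta\ge\frac{\eta\Delta}{16}.$$

*Step 3: rounding.* Only small classes have fractional $a_i$. While two coordinates are fractional, change them in opposite directions until one is integral, preserving $\sum\mu_ia_i$ and not decreasing $\langle\delta,a\rangle$. Round the last fractional coordinate, if any, in a direction that does not decrease $\langle\delta,a\rangle$. This changes the mass by at most $s$. The resulting union $A$ is a $w$-half with $\bar y(A)\ge\eta\Delta/32$.

*Step 4: the filter.* Define
$$\mathcal A=\{X:\bar y(X)\ge\eta\Delta/32\},\qquad\mathcal B=\Big\{X:\sum_{v\in X}|\bar y_v|\le\eta\Delta/64\Big\}.$$
Lemma 7, with $\omega_v=|\bar y_v|$ and $F=\emptyset$, shows that $(\mathcal A,\mathcal B,w)$ succeeds.

Every $Z\in\mathcal A\oplus\mathcal B$ has $\bar y(Z)\ge\eta\Delta/64$. For a uniformly random set $Z$, the mean of $\bar y(Z)$ is zero. Hoeffding's inequality gives
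$$|\mathcal A\oplus\mathcal B|\le2^n\exp\big(-\Omega(\Delta^2/\|y\|_2^2)\big).$$
Finally, $w^2n=\Omega(\Delta^2/\|y\|_2^2)$ because $\|y\|_1^2\le n\|y\|_2^2$. Apply Lemma 4. ∎

Put $s_0=n^{-3/7}L^{11/2}$.

**Corollary 9.** If $s\le s_0$, then $G$ admits saving $\Omega(1/s_0)$.

*Proof.* Let $T$ consist of the first $\lfloor0.1/s_0\rfloor$ vertices. The small classes meeting $T$ have mass at most $0.1$, so those missing $T$ have mass at least $0.39$. Each class missing $T$ contributes $\mu_i|T|$ to $\|\delta(T)\|_1$. Hence $\|\delta(T)\|_1\ge0.39|T|$, and Proposition 8 applies to the indicator vector of $T$. ∎

## 5. Finding a well-distributed subgraph

In this section and the next, assume (2) and $s>s_0$. Put
$$\theta=\frac{s^{1/3}}{L^2},\qquad d=\left\lceil\frac{L^2}{\theta^2}\right\rceil,\qquad D=d^2L^2,\qquad t=\left\lfloor\frac n{32D}\right\rfloor.$$
Since $d=\Theta(L^6s^{-2/3})$ and $s_0<s<L^{-30}$, we have
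$$ds=o(1),\qquad sL=o(d^{-1/2})=o(\theta),\qquad\frac n{d^2}=\Theta\!\left(\frac{ns^{4/3}}{L^{12}}\right)\ge n^{0.4}.\tag{4}$$

**Proposition 10.** Under these assumptions, $G$ admits saving $\Omega(n/d^2)$.

The proof occupies Sections 5 and 6. Greedily compute a maximal set $F_0$ of arcs with all out-degrees at most $d$ and all in-degrees at most $D$. Let $S$ be the set of vertices with in-degree exactly $D$. Then
$$|S|\le\frac{nd}D=\frac n{dL^2}.$$
By maximality, a vertex with out-degree below $d$ has fewer than $d$ neighbors outside $S$ in $G$.

### 5.1 At least half the vertices have out-degree below $d$

Supply $q$ and the colors of the vertices in $S$ as advice. This takes $O(n/(dL))$ bits. For $v\notin S$, let $\Lambda(v)$ be the set of colors in $\{1,\dots,q\}$ not used by its neighbors in $S$. This list contains the true color $c(v)$.

At least $0.4n$ vertices of $G-S$ have degree below $d$ in $G-S$.

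**Many long lists.** Suppose at least $0.2n$ of these vertices have $|\Lambda(v)|\ge d$. Delete them, since they can be colored greedily at the end. Solve list coloring on the rest of $G-S$ in time $O^*(2^{0.8n})$, using the $O^*(2^N)$ algorithm of [2] for $N$ vertices. Print $q$ if this instance is solvable and the supplied coloring of $S$ is proper. The saving is $\Omega(n)$.

**Many short lists.** Otherwise the set $T=\{v\notin S:|\Lambda(v)|<d\}$ has at least $0.2n$ vertices. In particular, $q<|S|+d$.

If fewer than $0.4|T|$ vertices of $T$ lie in small classes, then $\|\delta(T)\|_1\ge(\varphi-0.4)|T|$, and Proposition 8 gives saving $\Omega(n)$. So assume at least $0.4|T|$ of them lie in small classes.

Choose independent uniform signs $\sigma_i$ for the small classes, and put $\sigma_i=0$ for the big classes. Define $y_v=\sum_{i\in\Lambda(v)}\sigma_i$ for $v\in T$, and $y_v=0$ elsewhere. Then
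$$\|\delta(y)\|_1\ge\langle\sigma,\delta(y)\rangle=\sum_{v\in T}y_v\Big(\sigma_{c(v)}-\sum_i\mu_i\sigma_i\Big).$$
The right side has expectation at least $(0.4-ds)|T|\ge0.3|T|$. Also $\mathbb E\|y\|_2^2\le d|T|$. Hence some $\sigma$ satisfies
$$\|\delta(y)\|_1\ge0.2|T|+\frac{0.1\|y\|_2^2}d\ge\Omega\big(\sqrt{n/d}\big)\,\|y\|_2,$$
where the second step is the AM–GM inequality.

In particular $y\ne0$ and $\|\delta(y)\|_1/\|y\|_1=\Omega(d^{-1/2})$, so Proposition 8 applies by (4). Supplying $\sigma$ takes $O(|S|+d)=O(n/(dL))$ further bits. The saving is $\Omega(n/d)$.

### 5.2 More than half the vertices have out-degree $d$

Now $|F_0|\ge nd/2$. By conditional expectations, compute a partition $V=P\cup Q$ such that the set $F_1\subseteq F_0$ of arcs from $P$ to $Q$ has size at least $nd/8$. Below, degrees and neighborhoods in a set of arcs ignore orientation.

For each vertex $v$, divide its $F_1$-neighborhood in a fixed way into $\lceil\deg_{F_1}(v)/d\rceil$ *blocks* of size at most $d$. There are at most $3n$ blocks in total.

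Start with $H=\emptyset$ and perform at most $t$ rounds. In round $j$, look for a block $Y$ with
$$\|\delta(Y\setminus H)\|_2\ge\theta d.$$
If there is none, stop. Otherwise put $Y_j=Y\setminus H$ and add $Y_j$ to $H$. The sequence of chosen blocks is supplied as advice. Its length is
$$O(tL)=o(n/d^2).\tag{5}$$

**All $t$ rounds are completed.** For a uniform sign vector $\sigma$ and any vector $a$, Khintchine's inequality gives $\mathbb E|\langle\sigma,a\rangle|\ge\|a\|_2/\sqrt3$. So some $\sigma\in\{\pm1\}^q$ satisfies
$$\sum_{j=1}^t|\langle\sigma,\delta(Y_j)\rangle|\ge t\theta d/\sqrt3.$$
Let $\epsilon_j$ be the sign of the $j$th inner product. Supply these $t$ signs as advice, and put $y=\sum_j\epsilon_j\mathbf 1_{Y_j}$.

Then $\|\delta(y)\|_1\ge t\theta d/\sqrt3$. The sets $Y_j$ are disjoint, so $\|y\|_1=\|y\|_2^2\le td$. By Proposition 8, (4) and (5), the saving is
$$\Omega(t\theta^2d)-O(tL)\ge\Omega(tL^2)=\Omega(n/d^2).$$

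**The process stops early.** Let $F$ consist of the arcs of $F_1$ with both ends outside $H$, and put $m=|F|$. We have deleted at most $|H|D\le tdD\le nd/32$ arcs, so
$$nd/16\le m\le nd.$$
Define
$$\omega_v=\frac{\deg_{F_1}(v)+d}m.$$
Then $\omega(V)\le48$, and $\omega_v\le32/n$ for $v\in P$.

If $v\notin H$, then $N_F(v)$ is the disjoint union of the sets $Y\setminus H$ over the blocks $Y$ of $v$. If $v\in H$, it is empty. The stopping rule and the triangle inequality give
$$\|\delta(N_F(v))\|_2\le\theta m\,\omega_v\qquad(v\in V).\tag{6}$$

Consider three nonnegative integer vectors: the out-degrees in $F$, the in-degrees in $F$, and $m\omega$. Each has entries at most $2D$ and sum $\Theta(nd)$. If one of them, say $y$, has $\|\delta(y)\|_1\ge\theta\|y\|_1$, then
$$\frac{\|\delta(y)\|_1^2}{\|y\|_2^2}\ge\frac{\theta^2\|y\|_1}{2D}=\Omega(n/d^2),$$
and Proposition 8 and (5) finish the proof.

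For $x\in\mathbb R^V$ write
$$\alpha(x)=\frac1m\sum_{(v,u)\in F}x_v,\qquad\beta(x)=\frac1m\sum_{(v,u)\in F}x_u.$$
In the only remaining case, (6) holds and
$$\sum_i|\nu(I_i)-\mu_i|\le\theta\qquad\text{for each }\nu\in\{\alpha,\ \beta,\ \omega/\omega(V)\}.\tag{7}$$

## 6. The quadratic filter

We finish the proof of Proposition 10 under (6) and (7).

### 6.1 The covariance form

Define the quadratic form
$$\Phi(x)=\frac1m\sum_{(v,u)\in F}x_vx_u-\alpha(x)\beta(x).$$
It is the covariance of the values of $x$ at the two ends of a random arc. Let $\Phi(x,x')$ be the symmetric bilinear form with $\Phi(x,x)=\Phi(x)$. It vanishes when either argument is a constant vector.

Writing $v$ for the unit vector at $v$, we have
$$\Phi(v,x)=\frac{x(N_F(v))-\deg_F(v)\,\beta(x)}{2m}\qquad(v\in P).\tag{8}$$
For $v\in Q$ the same formula holds with $\alpha$ in place of $\beta$. In particular, $|\Phi(v,X)|\le\omega_v$ for every set $X$.

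For $v\in P$ and $x=I_i$, the numerator in (8) equals $\delta_i(N_F(v))+\deg_F(v)(\mu_i-\beta(I_i))$, and similarly for $v\in Q$. So (6) and (7) give
$$\Big(\sum_i\Phi(v,I_i)^2\Big)^{1/2}\le\theta\omega_v\qquad(v\in V).\tag{9}$$

Call a class $I_i$ *regular* if $\mu_i/2\le\nu(I_i)\le2\mu_i$ for all three choices of $\nu$ in (7). If this fails for some $\nu$, then $\mu_i\le2|\nu(I_i)-\mu_i|$. Hence the irregular classes have total mass at most $6\theta$. By (7), their total $\omega$-weight is $O(\theta)$.

Every class is an independent set, so
$$\Phi(I_i)=-\alpha(I_i)\beta(I_i)\le0.$$
For regular classes we moreover have
$$\Phi(I_i)\le-\mu_i^2/4,\qquad\omega(I_i)\le96\mu_i.\tag{10}$$

Put
$$b=\sum_{i\text{ regular}}\mu_i^2,\qquad\zeta=(b/L)^{1/3},\qquad w=10\sqrt L\,\zeta^2.$$

The classes with $\mu_i\ge s$ have total mass above $\frac12$, so $b\ge s/3$. For a regular class, (9) and (10) give
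$$\mu_i^2/4\le|\Phi(I_i)|\le\theta\,\omega(I_i)\le96\theta\mu_i.$$
Hence $b\le384\theta$. With $s<L^{-30}$, these bounds imply
$$L\theta\le\zeta\le L^{-3},\qquad b=L\zeta^3\le\zeta^2/L^2,\qquad2s\le w\le\zeta.\tag{11}$$

Call a vector $x$ *$\tau$-smooth* if $|\Phi(v,x)|\le\tau\omega_v$ for all $v$. Smoothness bounds the first-order effect on $\Phi$ of changing a few coordinates.

### 6.2 A smooth half with negative covariance

**Lemma 11.** There is a $12\zeta$-smooth $w$-half $A$ with $\Phi(A)\le-b/60$.

*Proof.* We sample twice. The first sample creates the negative covariance, and the second corrects the size.

*First sample.* Put each class into $A_0$ independently with probability $p=\frac12-3\zeta$. Since $\Phi$ vanishes on constant vectors, (10) gives
$$\mathbb E\Phi(A_0)=p(1-p)\sum_i\Phi(I_i)\le-b/20.$$
Always $\Phi(A_0)\ge-1$, so
$$\Pr[\Phi(A_0)\le-b/40]\ge b/40\ge\frac1{120n}.$$

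By Hoeffding's inequality, each of the following three properties fails with probability $e^{-\Omega(L^2)}$.

- The set $A_0$ is $\zeta$-smooth. Each $\Phi(v,A_0)$ has mean zero, and we use (9), $\zeta\ge L\theta$, and a union bound over $v$.
- $|\mu(A_0)-p|\le\zeta$. Here we use $\sum_i\mu_i^2\le b+(6\theta)^2\le37\zeta^2/L^2$.
- The small classes outside $A_0$ have mass at least $\frac15$. The mean of this mass exceeds $0.24$, and $\sum_{i\text{ small}}\mu_i^2\le s<L^{-30}$.

Fix an outcome $A_0$ having these three properties and $\Phi(A_0)\le-b/40$.

*Second sample.* Let $R$ be the union of the regular classes outside $A_0$, and let $U$ be the union of the irregular classes outside $A_0$. Then $\mu(R)\ge0.4$ and $\omega(U)=O(\theta)$. Put
$$\pi=\frac{\frac12-2w-\mu(A_0)}{\mu(R)}\in[0,10\zeta].$$
Form $A$ by adding each class in $R$ to $A_0$ independently with probability $\pi$.

The mass of $A$ has mean $\frac12-2w$ and variance at most $\pi b\le w^2/10$. With probability at least $0.9$, it lies in $[\frac12-3w,\frac12-w]$. In that event at most $4\zeta$ mass was added, so $A$ is a $w$-half.

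Write $\mathbf 1_A=x+z$, where
$$x=\mathbf 1_{A_0}+\pi\mathbf 1_R,\qquad z=\sum_{I_i\subseteq R}z_i\mathbf 1_{I_i}.$$
The $z_i$ are independent. Each has mean zero, variance at most $\pi$, and range of length one.

The vector $x$ differs from $(1-\pi)\mathbf 1_{A_0}-\pi\mathbf 1_U$ by a constant vector. Therefore $x$ is $11\zeta$-smooth, and
$$\Phi(x)=(1-\pi)^2\Phi(A_0)-2\pi(1-\pi)\Phi(A_0,U)+\pi^2\Phi(U)\le-\frac b{50}+O(\zeta^2\theta).$$
By (9) and Hoeffding's inequality, $z$ is $\zeta$-smooth with probability $1-o(1)$. In that event $A$ is $12\zeta$-smooth.

It remains to bound the last two terms of $\Phi(A)=\Phi(x)+2\Phi(x,z)+\Phi(z)$. The term $\Phi(x,z)$ has mean zero. By smoothness and (10), its variance is at most
$$\pi\sum_{I_i\subseteq R}\big(11\zeta\,\omega(I_i)\big)^2=O(\zeta^3b)=O(b^2/L).$$

The diagonal part $\sum_iz_i^2\Phi(I_i)$ of $\Phi(z)$ is nonpositive. The off-diagonal part has mean zero, and its variance is at most
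$$2\pi^2\sum_{I_i\subseteq R}\sum_j\Phi(I_i,I_j)^2\le2\pi^2\sum_{I_i\subseteq R}\big(\theta\,\omega(I_i)\big)^2=O(\zeta^2\theta^2b)=O(b^2/L).$$
The first inequality here follows from (9) by the triangle inequality over $v\in I_i$.

By Chebyshev's inequality, with probability at least $0.9$ we have
$$\Phi(A)\le-\frac b{50}+O\!\left(\frac b{\sqrt L}\right)\le-\frac b{60}.$$
All required events hold together with positive probability. ∎

### 6.3 The sumset is small

Define
$$\mathcal A=\{X:\Phi(X)\le-b/60\text{ and }X\text{ is }12\zeta\text{-smooth}\},$$
$$\mathcal B=\{X:\omega(X)\le48Kw\text{ and }F[X]\le K^2w^2m\}.$$
Given the advice, including the number $b$, membership in these families can be tested in polynomial time without knowing the coloring. By Lemmas 11 and 7, the filter $(\mathcal A,\mathcal B,w)$ succeeds.

**Lemma 12.** $|\mathcal A\oplus\mathcal B|\le2^n\exp(-\Omega(b^2n/w))$.

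*Proof.* Let $Z=X\oplus X'$ with $X\in\mathcal A$ and $X'\in\mathcal B$. Write $\mathbf 1_Z=\mathbf 1_X+e$, where $e\in\{0,\pm1\}^V$ is supported on $X'$.

By smoothness of $X$,
$$|\Phi(X,e)|\le12\zeta\,\omega(X')=O(\zeta w)=O(b/\sqrt L).$$
Since $\alpha(X'),\beta(X')\le\omega(X')$, we also have
$$|\Phi(e)|\le\frac{F[X']}m+\alpha(X')\beta(X')=O(w^2)=O(\zeta b).$$
Consequently
$$\Phi(Z)\le-b/100.\tag{12}$$

For $v\in P$ put $c_v(x)=2\Phi(v,x)$. By (8), the vector $c(x)\in\mathbb R^P$ depends only on the coordinates of $x$ in $Q$, and
$$\sum_{v\in P}c_v(x)=0,\qquad\Phi(x)=\sum_{v\in P}x_v\,c_v(x).\tag{13}$$

Smoothness of $X$ and the bound $\omega_v\le32/n$ on $P$ give $\|c(X)\|_2^2=O(\zeta^2/n)$. Formula (8) gives
$$\|c(e)\|_\infty\le2d/m=O(1/n),\qquad\|c(e)\|_1\le2\beta(X')=O(w).$$
Hence $\|c(e)\|_2^2=O(w/n)$. Since $\zeta^2\le w$, we obtain
$$\|c(Z)\|_2^2=O(w/n).\tag{14}$$

Now let $Z$ be a uniformly random subset of $V$, and condition on $Z\cap Q$. This fixes $c(Z)$. By (13), $\Phi(Z)$ is then a sum of independent variables with total mean zero and ranges of lengths $|c_v(Z)|$. If (14) holds, Hoeffding's inequality bounds the conditional probability of (12) by $\exp(-\Omega(b^2n/w))$. Every member of $\mathcal A\oplus\mathcal B$ satisfies both (12) and (14), which proves the lemma. ∎

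Both $w^2n$ and $b^2n/w$ are $\Omega(\zeta^4n)$, and $\zeta^4\ge\theta^4\ge d^{-2}$. By Lemma 4 and the advice bound (5), $G$ admits saving $\Omega(n/d^2)$. This completes the proof of Proposition 10. ∎

## 7. Proof of Theorem 1

It remains to verify (★). There are three cases.

1. **Assumption (2) fails.** Lemma 5 or Lemma 6 gives saving $\Omega(n)$.

2. **Assumption (2) holds and $s\le s_0$.** Corollary 9 gives saving $\Omega(n^{3/7}/L^{11/2})$. By (1), $q\ge0.49/s_0$, so $\gamma(n,q)=O(n^{3/7}/L^{17/3})$.

3. **Assumption (2) holds and $s>s_0$.** Proposition 10 and (4) give saving $\Omega(ns^{4/3}/L^{12})$. This is $\Omega(n^{3/7}/L^{14/3})$ because $s>s_0$. It is also $\Omega(n/(q^{4/3}L^{12}))$ by (1).

In each case the ratio of the saving to $\gamma(n,q)$ tends to infinity with $n$, uniformly over all graphs. This proves (★), and hence Theorem 1. ∎
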